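# ON THE HASSE PRINCIPLE FOR RANDOM FANO COMPLETE INTERSECTIONS

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $k$ be a number field, $O$ its ring of integers, and $d_1,\dots,d_r\ge 2$ integers whose sum $D$ is at most $n$. Let $V$ be the space of $r$-tuples $F=(F_1,\dots,F_r)$ of forms of degrees $d_1,\dots,d_r$ in $n+1$ variables, and $X_F\subset\mathbb P^n$ the zero set of $F$. For general $F$, this is a smooth Fano variety of dimension $n-r$ and index $\iota=n+1-D$. We leave out plane conics, for which the Hasse principle is classical. In all the other cases $n-r\ge2$.

We define the size $|F|$ to be the $[k:\mathbb Q]$-th power of the largest absolute value of a conjugate of a coefficient of $F$, and put
$$\mathcal F(A)=\{F\in V_O\mid |F|\le A\}.$$
A property holds for *almost all* $F$ if the proportion of $\mathcal F(A)$ on which it fails tends to $0$ as $A\to\infty$. We call $F$ *locally soluble* if $X_F(k_v)\ne\emptyset$ for every place $v$. Let $p_v$ be the probability that $X_F(k_v)\neq\emptyset$ when the coefficients of $F$ are chosen uniformly from the unit ball of $k_v$.

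For $k=\mathbb Q$ and $r=1$, Poonen and Voloch conjectured that the proportion of $F$ with $X_F(k)\ne\emptyset$ tends to $\prod_vp_v$ (see [10]). They showed that this product is the density of the locally soluble $F$, and Bright, Browning and Loughran extended this to general families (see [5]). So the conjecture says that the Hasse principle holds for almost all $F$. Birch proved the Hasse principle for every smooth hypersurface whose dimension is exponentially large in the degree (see [3]), and Brüdern and Dietmann treated random diagonal equations (see [7]). Browning, Le Boudec and Sawin proved the conjecture of Poonen and Voloch in every case except that of cubic surfaces (see [6]). Le Boudec studied the smallest point on a random hypersurface over $\mathbb Q$ (see [8]). For cubic surfaces over $\mathbb Q$, Bhargava's work on plane cubics gives a positive proportion with a rational point (see [2]), and Beneish and Keyes computed the conjectural proportion (see [1]). Wittenberg proved the Hasse principle for sufficiently general quartic del Pezzo surfaces, assuming Schinzel's hypothesis and the finiteness of Tate–Shafarevich groups (see [13]).

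We prove that, for every $k$ and every $(n;d_1,\dots,d_r)$ as above, *almost all $X_F$ satisfy the Hasse principle*, and that
$$\lim_{A\to\infty}\frac{\#\{F\in\mathcal F(A)\mid X_F(k)\neq\emptyset\}}{\#\mathcal F(A)}=\prod_vp_v>0 .$$
This includes the following cases, for which we know of no earlier unconditional proof even over $\mathbb Q$:

(1) cubic surfaces in $\mathbb P^3$,

(2) quartic del Pezzo surfaces in $\mathbb P^4$,

(3) intersections of a quadric and a cubic in $\mathbb P^5$,

(4) intersections of three quadrics in $\mathbb P^6$.

Case (1) completes the proof of the conjecture of Poonen and Voloch for Fano hypersurfaces.

We also show that the smallest rational point typically has height about $A^{r/\iota}$. For almost all $F$ we count the points of height at most $B$, for $B$ up to slightly more than $A^{n/2}$. In this count $B$ is tied to $A$ and the Euler product is truncated, so it does not prove Manin's conjecture for any single variety.

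The cusp estimate in §2 follows Yukie's paper [14]. He bounds an incomplete theta series on a Siegel set by a product of factors $\sup(1,\lambda^{-1}t^{-\gamma})$, one for each weight $\gamma$. He discards the terms whose coordinates force a degeneracy, and compares the remaining weights with $2\rho$. We apply such a bound and comparison to the theta series of the forms vanishing at one rational point. The Siegel set is that of $\mathrm{GL}(n)$, and it records the shape of the lattice of linear forms vanishing at a point. The comparison with $2\rho$ turns out to be the Fano condition $D\le n$.

The use of a second moment, of the lattices of forms through one and two points, and of small linear forms to produce short vectors in them, is taken from [6]. We differ from [6] in removing the cusp of the Siegel set before taking the second moment. After this, the forms through *any* two remaining points of height about $B$ are spanned by vectors of size $O(B^{2/n})$. This suffices for the Hasse principle unless $X_F$ is an intersection of $r$ quadrics in $\mathbb P^{2r}$, as in cases (2), (4). To include these, we show that a non-zero term of the dual theta series forces an algebraic relation between the reduced bases at the two points.

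The one point case is treated in §2 and the two point case in §3. The main results are Theorems (4.1), (4.4) in §4.

## §1 Preliminaries

Let $N=\dim V$. Note that $n\ge3$ and $r\le n/2$. Implied constants may depend on $k,n,d_1,\dots,d_r$, on $\epsilon$, and on the function $\Phi$ fixed below. Other dependence is shown by subscripts.

For a place $v$, let $|\cdot|_v$ be the normalized absolute value, and $q_v$ the order of the residue field if $v$ is finite. On $k_v^m$, let $\|\cdot\|_v$ be the maximum norm if $v$ is finite, and the $[k_v:\mathbb R]$-th power of the Euclidean norm otherwise. The height of a point of projective space is $H(x)=\prod_v\|x\|_v$. The height $H(W)$ of a subspace $W\subset k^m$ is that of its Plücker point, and it equals the height of the annihilator of $W$.

We define the size $|z|$ of any $z\in k^m$ as in the introduction. A non-zero integral vector has size at least $1$. For $T\ge1$, the number of $z\in O$ with $|z|\le T$ is $\asymp T$. A fractional ideal $\mathfrak a$ has $\ll_{\mathfrak a}\sup(1,T)$ elements of size at most $T$, and only the element $0$ if $T$ is small enough.

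Let $\mathbb A$ be the ring of adeles. We choose Haar measures on the $k_v$ so that each $O_v$ and $\mathbb A/k$ have volume $1$. For a $k$-vector space $W$, we give $W_{\mathbb A}/W_k$ volume $1$. As in [14], $\underline A$ denotes the idele equal to $A^{1/[k:\mathbb Q]}$ at the infinite places and to $1$ elsewhere. We always assume $A\ge1$.

Let $\Omega_v\subset V_{k_v}$ be the set where all coordinates have absolute value at most $1$, and $\Omega=\prod_v\Omega_v$. Then $\mathcal F(A)=\{F\in V_k\mid \underline A^{-1}F\in\Omega\}$ and $\#\mathcal F(A)\asymp A^N$. The points $\underline A^{-1}F$, $F\in\mathcal F(A)$, become equidistributed in $\Omega$ as $A\to\infty$.

Let $\mathcal P$ be the space of real Schwartz–Bruhat functions on $V_{\mathbb A}$ whose Fourier transforms have compact support. It is closed under multiplication. We fix $\Phi=\prod_v\Phi_v\in\mathcal P$ such that $\Phi_v$ is the characteristic function of $\Omega_v$ for finite $v$, while for infinite $v$ we have $\Phi_v\ge0$ everywhere and $\Phi_v\ge1$ on $\Omega_v$. For a subspace $W\subset V$ and $\Psi\in\mathcal P$, put
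$$\Theta_W(\Psi,A)=\sum_{F\in W_k}\Psi(\underline A^{-1}F).$$
The next lemma holds with any coordinate space $k^m$ in place of $V$.

**Lemma (1.1)** *For $\Psi\in\mathcal P$, there are a fractional ideal $\mathfrak a$ and a constant $C$ with the following properties. Let $W\subset V$ be a subspace with a $k$-basis $G_1,\dots,G_w\in V_O$. Let $W^*(A)$ be the set of linear maps $\xi:W_k\to k$ such that $\xi(G)\in\mathfrak a$ and $|\xi(G)|\le C|G|/A$ for all $G\in W_k\cap V_O$. Then:*

(1) $\displaystyle\Big|A^{-w}\Theta_W(\Psi,A)-\int_{W_{\mathbb A}}\Psi\Big|\le(\#W^*(A)-1)\int_{W_{\mathbb A}}|\Psi|$.

(2) $\#W^*(A)\ll_\Psi\prod_j\sup(1,|G_j|/A)$. *If all the $|G_j|/A$ are small enough in terms of $\Psi$, then $W^*(A)=\{0\}$.*

(3) $\#\{F\in W_k\cap V_O\mid |F|\le A\}\ll A^wH(W)^{-1}\prod_j\sup(1,|G_j|/A)$.

*Proof.* Let $\Psi_W$ be the restriction of $\Psi$ to $W_{\mathbb A}$. By the Poisson summation formula,
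$$A^{-w}\Theta_W(\Psi,A)=\sum_{\xi\in W_k^*}\widehat{\Psi_W}(\underline A\xi).$$
The function $\widehat{\Psi_W}$ is obtained by integrating $\widehat\Psi$ along the fibers of $V^*_{\mathbb A}\to W^*_{\mathbb A}$. So a term vanishes unless $\underline A\xi$ is the restriction of an element of the compact support of $\widehat\Psi$. For suitable $\mathfrak a$ and $C$, this forces $\xi\in W^*(A)$. Each term is at most $\int|\Psi_W|$ in absolute value, and (1) follows.

Statement (2) holds because $\xi$ is determined by its coordinates $\xi(G_j)$.

For (3), we apply (1), (2) to $\Phi$ and use $\int_{W_{\mathbb A}}\Phi\ll H(W)^{-1}$. To see this bound, pass at each place from the $G_j$ to an orthonormal basis of $W_{k_v}$, or to an $O_v$-basis of its integral vectors if $v$ is finite. The change of variables gives the factor $\|G_1\wedge\dots\wedge G_w\|_v^{-1}$.

Q.E.D.

Let $U\subset k^{n+1}$ be a subspace of dimension $m$. It has a $k$-basis $\ell_1,\dots,\ell_m\in O^{n+1}$ such that
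$$|\ell_1|\le\dots\le|\ell_m|,\qquad |\ell_1|\cdots|\ell_m|\asymp H(U).$$
The upper bound for the product is Minkowski's second theorem over $k$ (see [4]), and the lower bound is Hadamard's inequality. We fix such a basis for each $U$ and call it *reduced*.

**Definition (1.2)** *Let $M_j$ be the least power of $2$ with $M_j\ge|\ell_j|$. Write $M_j=\lambda t_j$ with $\lambda>0$ and $t_1\cdots t_m=1$. We call $(\lambda,t)$ the type of $U$, and put $t^{2\rho}=\prod_{i<j}t_j/t_i$.*

Thus $\lambda^m\asymp H(U)$, and $t_1\le\dots\le t_m$ are the inequalities of a Siegel set for $\mathrm{GL}(m)$. The case $R=1$ of (2) below is due to Schmidt [12].

**Lemma (1.3)** (1) *The number of $U$ of type $(\lambda,t)$ is $\ll\lambda^{m(n+1)}t^{-2\rho}$.*

(2) *For $R\ge1$, the number of $U$ with $H(U)\le T$ and $t_m\ge R$ is $\ll R^{-1/2}T^{n+1}$. In particular, the number of all $U$ with $H(U)\le T$ is $\ll T^{n+1}$.*

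*Proof.* Replace each $\ell_j$ by $\ell_j+\sum_{i<j}c_{ij}\ell_i$, where $c_{ij}\in O$ and $|c_{ij}|\le M_j/M_i$. This gives $\gg t^{2\rho}$ bases of $U$ whose $j$-th member has size $\ll M_j$. Since $M_j\ge1$, the total number of integral $m$-tuples with these sizes is $\ll\prod_jM_j^{n+1}$. This proves (1).

A type is determined by $\lambda^m$ and the ratios $s_j=t_{j+1}/t_j$, all of which belong to $\{1,2,4,\dots\}$. Also $t^{2\rho}\ge\prod_js_j\ge t_m$. So $t^{-2\rho}\le R^{-1/2}\prod_js_j^{-1/2}$ if $t_m\ge R$. Summing (1) over the types gives (2).

Q.E.D.

By the reduced basis and the type of a point $x\in\mathbb P^n(k)$, we mean those of the $n$-dimensional space of linear forms vanishing at $x$. For $R,B\ge1$, we define
$$L(R,B)=\{x\in\mathbb P^n(k)\mid B/R\le H(x)\le B,\ t_n\le R\}.$$
By Lemma (1.3) and dyadic summation,

$$\sum_{H(x)\le B}H(x)^{-D}\ll B^\iota,\qquad \sum_{\substack{H(x)\le B\\ x\notin L(R,B)}}H(x)^{-D}\ll R^{-1/2}B^\iota.\tag{1.4}$$

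For distinct points $x,y$, let $V_x=\{F\in V\mid F(x)=0\}$ and $V_{x,y}=V_x\cap V_y$. Their codimensions are $r$ and $2r$. If $G$ is a form of degree $d_s$, we write $Ge_s$ for the element of $V$ with $G$ in the $s$-th position and $0$ elsewhere.

**Lemma (1.5)** *Let $(\ell_i)$, $(\ell'_j)$ be the reduced bases of $x\neq y$.*

(1) *$V_x$ is spanned by the elements $\ell_iGe_s$, where $G$ is a monomial of degree $d_s-1$.*

(2) *$V_{x,y}$ is spanned by the elements $\ell_i\ell'_jGe_s$, where $G$ is a monomial of degree $d_s-2$.*

*Proof.* The spans do not depend on the choice of bases or coordinates. So we may assume that $x=(1:0:\dots:0)$ and $y=(0:1:0:\dots:0)$ in coordinates $X_0,\dots,X_n$. Then (1) is clear. For (2), every monomial of degree $d\ge2$ other than $X_0^d,X_1^d$ is divisible by some $X_aX_b$ with $a\ne0$, $b\ne1$.

Q.E.D.

We now introduce the local densities. Let $K_v\subset\mathrm{GL}(n+1,k_v)$ be the group preserving $\|\cdot\|_v$. Let $\mu_v$ be the $K_v$-invariant probability measure on the unit sphere of $k_v^{n+1}$, and also its image on $\mathbb P^n(k_v)$. Put $\mu=\prod_v\mu_v$.

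We call $F\in V_{k_v}$ *smooth* if its Jacobian matrix has rank $r$ at all geometric points of $X_F$. In that case, the map from the sphere to $k_v^r$ given by $F$ is a submersion along the zero fiber. So the image of $\mu_v$ has a continuous density near $0$, and we denote its value at $0$ by $\sigma_v(F)$. On the open set of smooth $F$, the function $\sigma_v$ is continuous, and $\sigma_v(F)>0$ if and only if $X_F(k_v)\ne\emptyset$. We put $\sigma_v=0$ on the complement, which has measure zero.

For $P\ge1$, let $S(P)$ consist of the infinite places and the places with $q_v\le P$. We define a function on $V_{\mathbb A}$ by
$$\sigma_P=\prod_{v\in S(P)}\sigma_v .$$

Represent points of $\mathbb P^n(k_v)$ by vectors of norm $1$. Let $\delta_x$ be the measure on $V_x(k_v)$ obtained by dividing the measure on $V_{k_v}$ by that on $k_v^r$, using the map $F\mapsto F(x)$. For $x\neq y$, define $\delta_{x,y}$ on $V_{x,y}(k_v)$ in the same way, using $F\mapsto(F(x),F(y))$. Put $\Delta_v(x,y)=\|x\wedge y\|_v\le1$. We use the symbols $\delta_x,\delta_{x,y}$ for the products over all places also. For rational points, rescaling the representatives shows that

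$$\int_{V_x(\mathbb A)}\Psi=\frac{\delta_x(\Psi)}{H(x)^{D}},\qquad \int_{V_{x,y}(\mathbb A)}\Psi=\frac{\delta_{x,y}(\Psi)}{H(x)^{D}H(y)^{D}}.\tag{1.6}$$

Let $\|\cdot\|_\Phi$ be the $L^2$-norm for the measure $\Phi(F)dF$ on $V_{\mathbb A}$.

**Lemma (1.7)** (1) *As measures on $V_{k_v}$,*
$$\sigma_v\,dF=\int\delta_x\,d\mu_v(x),\qquad\sigma_v^2\,dF=\iint_{x\ne y}\delta_{x,y}\,d\mu_v(x)d\mu_v(y).$$

(2) *If $v$ is finite, $\delta_x(\Phi_v)=1$ and $\delta_{x,y}(\Phi_v)=\Delta_v(x,y)^{-r}$. If $v$ is infinite, $\delta_x(\Phi_v)\ll1$ and $\delta_{x,y}(\Phi_v)\ll\Delta_v(x,y)^{-r}$.*

(3) *The functions $\sigma_P$ converge to a function $\sigma$, in norm and almost everywhere for $\Phi\,dF$. We have $\|\sigma_P\|_\Phi\le\|\sigma\|_\Phi<\infty$ and $\|\sigma-\sigma_P\|_\Phi\ll P^{-1/2}$.*

(4) *For almost every $F=(F_v)\in\Omega$, we have $\sigma(F)>0$ if and only if $X_{F_v}(k_v)\ne\emptyset$ for all $v$.*

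*Proof.* Consider the Leray measure on the manifold of triples $(F,x,y)$ with $F(x)=F(y)=0$, where $x,y$ are non-proportional vectors on the sphere. Integrating first over $F$ gives the right side of the second formula in (1). Integrating first over $(x,y)$ gives the left side, provided that two sets can be neglected. One is the diagonal of $X_F(k_v)^2$, which is null for smooth $F$ since $\dim X_F>0$. The other is the set of triples with $F$ not smooth. Since $\mathrm{GL}(n+1)$ is transitive on pairs of distinct geometric points, the non-smooth $F$ form a proper subvariety of every $V_{x,y}$. So this set is null too. The first formula is proved in the same way.

For (2), the statements on $\delta_x$ are clear. Using $K_v$, we may assume that $x=(1,0,\dots,0)$ and $y=(a,b,0,\dots,0)$, with $|b|_v=\Delta_v(x,y)$. If $c_j$ is the coefficient of $X_0^{d-j}X_1^j$ in a form $G$ of degree $d$, then
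$$G(x)=c_0,\qquad G(y)-a^dG(x)=b(c_1a^{d-1}+\dots+c_db^{d-1}).$$
The vector $(a^{d-1},\dots,b^{d-1})$ has norm $1$ if $v$ is finite, and norm $\asymp1$ otherwise. So each of the $r$ forms contributes a factor $|b|_v^{-1}$, and (2) follows.

The set $\{\Delta_v\le\eta\}$ has measure $\ll\eta^n$ for infinite $v$. For finite $v$, the set $\{\Delta_v\le q_v^{-j}\}$ has measure at most $q_v^{-jn}$. By (1) and (2), $\int\sigma_v^2\Phi_v$ is therefore finite for infinite $v$. For finite $v$, the $\sigma_v$ are independent random variables on $\prod_{v<\infty}\Omega_v$, with mean $1$ and variance at most
$$\sum_{j\ge1}q_v^{j(r-n)}\le2q_v^{-2}.$$
Hence $\|\sigma_P\|_\Phi$ is increasing and bounded, and for $P'>P$,
$$\|\sigma_{P'}-\sigma_P\|_\Phi^2=\|\sigma_{P'}\|_\Phi^2-\|\sigma_P\|_\Phi^2\ll P^{-1}.$$
By Kolmogorov's theorem, $\sum_v(\sigma_v-1)$ converges almost everywhere. So does $\sum_v(\sigma_v-1)^2$, whose mean is finite. Where both converge, $\prod_v\sigma_v$ converges and vanishes only if one of its factors does. This proves (3) and (4).

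Q.E.D.

Finally, we use the theorem of Schanuel [11] and Peyre (§6 of [9]): the number of $x\in\mathbb P^n(k)$ with $H(x)\le B$ is asymptotic to $c_0B^{n+1}$ for some $c_0>0$, and these points become equidistributed in $\mathbb P^n(\mathbb A)$ with respect to $\mu$. Put $c=(n+1)c_0/\iota$, and let $[x]$ be the unit mass at $x$. By partial summation,

$$\omega_B=\frac1{cB^\iota}\sum_{H(x)\le B}H(x)^{-D}[x]\ \longrightarrow\ \mu\quad\text{weakly as }B\to\infty.\tag{1.8}$$

## §2 One point case

In this section we estimate the contribution of the cusp. Let $N_F(B)$ be the number of $x\in X_F(k)$ with $H(x)\le B$. Let $\theta_x(A)$ be the number of $F\in\mathcal F(A)$ with $F(x)=0$.

**Theorem (2.1)** *Let $\epsilon>0$, $R\ge1$ and $1\le B\le A^{n-\epsilon}$. Then*
$$\sum_{F\in\mathcal F(A)}N_F(B)=\sum_{H(x)\le B}\theta_x(A)\ll A^{N-r}B^\iota,$$
*and the points $x\notin L(R,B)$ contribute $\ll A^{N-r}B^\iota(R^{-1/2}+A^{-\epsilon/2})$ to this sum.*

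*Proof.* For a type $(\lambda,t)$, we define
$$h(\lambda,t)=\prod_{j=1}^n\sup(1,A^{-1}\lambda t_j).$$
A direct use of Lemma (1.1) would give one factor $\sup(1,A^{-1}\lambda t_j)$ for each basis element of $V_x$, which is too many. We reduce the loss to $h(\lambda,t)^D$ by an arithmetic form of the base point free pencil trick.

**Lemma (2.2)** *For $\epsilon'>0$, there is a finite set of integral linear forms such that for every $x\in\mathbb P^n(k)$, two of them, $u$ and $u'$, satisfy $u(x)\ne0$ and*
$$H(u(x):u'(x))\gg_{\epsilon'}H(x)^{1-\epsilon'}.$$

*Proof.* Take $J>\sup(n,n/\epsilon')$ and integral forms $u_1,\dots,u_J$, any $n+1$ of which are linearly independent. There are constants $C_v\ge1$, almost all equal to $1$, such that for every $x$ we have $|u_i(x)|_v\le C_v\|x\|_v$ for all $i$, and $|u_i(x)|_v\ge C_v^{-1}\|x\|_v$ for all but at most $n$ indices $i$.

Choose $u$ among the $u_i$ with $u(x)\neq0$, and put
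$$\gamma_v=\log\frac{C_v\|x\|_v}{|u(x)|_v},\qquad \gamma_{i,v}=\log\frac{C_v\|x\|_v}{\sup(|u(x)|_v,|u_i(x)|_v)}.$$
Then $0\le\gamma_{i,v}\le\gamma_v$, and $\gamma_{i,v}\le2\log C_v$ for all but at most $n$ indices $i$. By the product formula,
$$\sum_i\sum_v\gamma_{i,v}\le n\log H(x)+O_J(1).$$
On the other hand, $\sum_v\gamma_{i,v}=\log H(x)-\log H(u(x):u_i(x))+O_J(1)$. We take for $u'$ the form $u_i$ for which this sum is least.

Q.E.D.

**Lemma (2.3)** *If $x$ has type $(\lambda,t)$, then for any $\epsilon'>0$,*
$$\theta_x(A)\ll_{\epsilon'}A^{N-r}H(x)^{-D+\epsilon'}h(\lambda,t)^D.$$

*Proof.* Write $H=H(x)$ and $h=h(\lambda,t)$. Constants in this proof may depend on $\epsilon'$. Let $N_d$ be the dimension of the space of forms of degree $d$. Let $Y$ be the number of integral forms $G$ of degree $d$ with $|G|\le A$ and $G(x)=0$. Since $\epsilon'$ is arbitrary, it suffices to show that $Y\ll A^{N_d-1}H^{-d+d\epsilon'}h^d$.

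Represent $x$ by an integral vector of size $\ll H$. Take $u,u'$ from Lemma (2.2), and put $a=u(x)$, $b=u'(x)$. Consider the tuples $(G,l_0,\dots,l_{d-1})$, where $G$ is as above and the $l_i$ are integral linear forms of size at most $A$. There are $\gg YA^{(n+1)d}$ of them. Such a tuple is determined by the $l_i$ and the form
$$G'=G+\sum_{i=0}^{d-1}u^i(u')^{d-1-i}l_i .$$
We count the tuples again in three steps.

First, $|G'|\ll A$, so there are $\ll A^{N_d}$ choices of $G'$.

Next, the integers $z_i=l_i(x)$ have size $\ll AH$ and satisfy $\sum_ia^ib^{d-1-i}z_i=G'(x)$. The difference of two solutions lies in a hyperplane of $k^d$ of height $\asymp H(a:b)^{d-1}$. This hyperplane has a basis consisting of the vectors $(0,\dots,0,a,-b,0,\dots,0)$, whose size is $\ll H$. By Lemma (1.1)(3), the number of choices of $(z_i)$ is
$$\ll(AH)^{d-1}H(a:b)^{1-d}\ll A^{d-1}H^{d\epsilon'}.$$

Finally, two forms $l_i$ with the same value $z_i$ differ by a form vanishing at $x$. By Lemma (1.1)(3) and the reduced basis of $x$, there are $\ll A^nH^{-1}h$ choices for each $l_i$.

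Therefore,
$$YA^{(n+1)d}\ll A^{N_d}\cdot A^{d-1}H^{d\epsilon'}\cdot(A^nH^{-1}h)^d,$$
which is the required bound.

Q.E.D.

We divide the points of height at most $B$ into two parts.

(1) Points with $\lambda t_n\le A$.

By Lemma (1.5), $V_x$ has an integral basis of size at most $A$. So Lemma (1.1)(1), (2), formula (1.6) and Lemma (1.7)(2) give
$$\theta_x(A)\le\Theta_{V_x}(\Phi,A)\ll A^{N-r}H(x)^{-D}.$$
By (1.4), these points contribute $\ll A^{N-r}B^\iota$, and those outside $L(R,B)$ contribute $\ll A^{N-r}B^\iota R^{-1/2}$.

(2) Points with $\lambda t_n>A$.

Fix a type, and let $m\ge1$ be the number of $j$ with $\lambda t_j>A$. Since $t_1\cdots t_n=1$,
$$(t_{n-m+1}\cdots t_n)^n=\prod_{i\le n-m<j}\frac{t_j}{t_i}\le t^{2\rho}.$$
We now use $D\le n$ and $\lambda^n\ll B\le A^{n-\epsilon}$. They give
$$h(\lambda,t)^Dt^{-2\rho}\le h(\lambda,t)^nt^{-2\rho}\le(\lambda/A)^{nm}\ll A^{-\epsilon}.$$
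By Lemmas (1.3)(1) and (2.3), the points of this type contribute $\ll_{\epsilon'}A^{N-r-\epsilon}B^{\iota+\epsilon'}$. There are $\ll(\log2B)^n$ types. Taking $\epsilon'=\epsilon/(4n)$, the total is $\ll A^{N-r-\epsilon/2}B^\iota$.

The two parts together prove Theorem (2.1).

Q.E.D.

## §3 Two point case

In this section we estimate the incomplete theta series in which both points are restricted to $L(R,B)$. Put
$$\kappa=\frac1{2n(r+1)(N+n^2)}.$$

**Theorem (3.1)** *Fix $R\ge1$. If $A,B\to\infty$ with $B\le A^{n/2+\kappa}$, then*
$$\limsup\ \frac{A^{2r-N}}{(cB^\iota)^2}\sum_{\substack{x,y\in L(R,B)\\x\ne y}}\Theta_{V_{x,y}}(\Phi,A)\le\|\sigma\|_\Phi^2.$$

*Proof.* For distinct rational points, put $\Delta(x,y)=\prod_v\Delta_v(x,y)$. By Lemma (1.7)(2), $\delta_{x,y}(\Phi)\ll\Delta(x,y)^{-r}$. We first show that close pairs contribute little.

**Lemma (3.2)** *For $0<\eta\le1$,*
$$\sum_{\substack{H(x),H(y)\le B,\ x\ne y\\ \Delta(x,y)\le\eta}}\Delta(x,y)^{-r}\ll\eta B^{2n+2}.$$

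*Proof.* If $U\subset k^{n+1}$ is the plane spanned by $x,y$, then $\Delta(x,y)=H(U)/(H(x)H(y))$. So only planes with $H(U)\le\eta B^2$ occur.

Fix such a plane and an infinite place $v$. Any two distinct points of $\mathbb P(U)$ of height at most $B$ satisfy $\Delta_v\ge\Delta\ge H(U)/B^2$. The function $\Delta_v^{1/[k_v:\mathbb R]}$ is the chordal distance on $\mathbb P(U)(k_v)\cong\mathbb P^1(k_v)$, which has real dimension $[k_v:\mathbb R]$. By packing, there are $\ll B^2/H(U)$ such points.

By Lemma (1.3)(2), the number of pairs with $\Delta\le\eta$ is therefore
$$\ll\sum_{H(U)\le\eta B^2}\frac{B^4}{H(U)^2}\ll\eta^{n-1}B^{2n+2}.$$
Since $n-1-r\ge1$, the lemma follows by summing over dyadic ranges of $\Delta$.

Q.E.D.

The reduced bases of the points of $L(R,B)$ have size at most $T$, for some $T\asymp_RB^{1/n}$. Since $A\ge B^{2/(n+2\kappa)}$,
$$T^2/A\ll_RB^{4\kappa/n^2}\le B^\kappa.$$
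Let $V_{x,y}^*(A)$ be the set attached to $\Phi$ and $W=V_{x,y}$ in Lemma (1.1). By Lemmas (1.1)(2) and (1.5)(2), all distinct $x,y\in L(R,B)$ satisfy

$$\#V_{x,y}^*(A)\ll_RB^{N\kappa}.\tag{3.3}$$

**Definition (3.4)** *A pair of distinct points $x,y\in L(R,B)$ is exceptional if $V^*_{x,y}(A)\ne\{0\}$.*

When $B=o(A^{n/2})$, there are no exceptional pairs for large $A$. In general we use the following two lemmas.

**Lemma (3.5)** *Let $Q$ be a non-zero $n\times n$ matrix over $k$. There is a non-zero polynomial of degree at most $2n^2$ in the entries of two $n\times(n+1)$ matrices $E,E'$, which vanishes whenever $Q=EZ\,{}^tE'$ for some symmetric matrix $Z$.*

*Proof.* Let $\phi_{E,E'}$ be the linear map $Z\mapsto EZ\,{}^tE'$ on symmetric matrices, and $\beta$ its largest rank as $E,E'$ vary. This rank is attained for general $E,E'$. Their kernels are then spanned by independent vectors $x,y$, and $\phi_{E,E'}$ kills $x\,{}^tx$ and $y\,{}^ty$. Since $n\ge3$,
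$$\beta\le\binom{n+2}2-2=n^2-\binom{n-1}2<n^2.$$

Choose $E_0,E_0'$ of rank $\beta$ in this sense, and let $I$ be the image of $\phi_{E_0,E'_0}$. The orbit of $Q$ under $\mathrm{GL}(n)_k\times\mathrm{GL}(n)_k$ spans the space of all $n\times n$ matrices, so it is not contained in $I$. Hence there are $g,g'\in \mathrm{GL}(n)_k$ such that $Q\notin gI\,{}^tg'$, and this space is the image of $\phi_{gE_0,g'E_0'}$.

Adjoin the column $Q$ to the matrix of $\phi_{E,E'}$. The resulting matrix has rank $\beta+1$ at $(gE_0,g'E_0')$, and rank at most $\beta$ whenever $Q$ is in the image of $\phi_{E,E'}$. One of its minors of order $\beta+1$ is the required polynomial.

Q.E.D.

**Lemma (3.6)** *The number of exceptional pairs is $\ll_RB^{2n+2+n^2\kappa-1/n}$.*

*Proof.* Let $(x,y)$ be exceptional, and $0\ne\xi\in V^*_{x,y}(A)$. Let $E,E'$ be the matrices whose rows are the reduced bases $(\ell_i),(\ell'_j)$. By Lemma (1.5)(2), there are an index $s$ and a monomial $G$ of degree $d_s-2$ such that
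$$Q=\big(\xi(\ell_i\ell'_jGe_s)\big)_{i,j}\ne0.$$
The entries of $Q$ lie in $\mathfrak a$ and have size $\ll T^2/A$. So $Q$ belongs to a set of $\ll_RB^{n^2\kappa}$ matrices, which is independent of $x,y$.

The functional $q\mapsto\xi(qGe_s)$ is defined on the quadratic forms $q$ vanishing at $x,y$. Extend it to all quadratic forms. Its value on a product of two linear forms is then a symmetric bilinear form. Hence $Q=EZ\,{}^tE'$ with $Z$ symmetric.

The $2n(n+1)$ entries of $E,E'$ range over a set of $\asymp T$ elements of $k$. By Lemma (3.5) and the Schwartz–Zippel bound, each $Q$ allows $\ll T^{2n(n+1)-1}$ pairs $(E,E')$. Since $(E,E')$ determines $(x,y)$, the lemma follows.

Q.E.D.

We now apply Lemma (1.1)(1) and (1.6) to each term of the sum in the theorem.

(1) The error terms.

Only exceptional pairs give an error. By (3.3), the total error in the normalized sum is
$$\ll_RB^{N\kappa-2n-2}\sum_{(x,y)\text{ exceptional}}\Delta(x,y)^{-r}.$$
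We split this sum at $\Delta=\eta_0$, where $\eta_0=B^{-1/(n(r+1))}$. By Lemmas (3.2) and (3.6), the error is
$$\ll_RB^{N\kappa}\big(\eta_0+\eta_0^{-r}B^{n^2\kappa-1/n}\big)\ll B^{(N+n^2)\kappa}\eta_0=\eta_0^{1/2}.$$
This tends to $0$.

(2) The main terms.

Their normalized sum is
$$\sum_{\substack{x,y\in L(R,B)\\x\ne y}}\omega_B(x)\omega_B(y)\delta_{x,y}(\Phi).$$
Fix $0<\eta<1$. We have $\omega_B(x)\ll_RB^{-n-1}$ on $L(R,B)$. So by Lemma (3.2), the pairs with $\Delta\le\eta$ contribute $O_R(\eta)$.

If $\Delta(x,y)>\eta$, then $\Delta_v(x,y)>\eta$ for all $v$, and hence $\Delta_v(x,y)=1$ for $v\notin S(1/\eta)$. For such pairs, $\delta_{x,y}(\Phi)$ is the value of the function
$$\chi(x,y)=\prod_{v\in S(1/\eta)}\delta_{x,y}(\Phi_v)\,\mathbf 1_{\{\Delta_v(x,y)\ge\eta\}}.$$
This function is non-negative, bounded and upper semicontinuous on $\mathbb P^n(\mathbb A)^2$. By (1.8) and Lemma (1.7)(1), (3), the upper limit of the contribution of these pairs is at most
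$$\iint\chi\,d\mu\,d\mu\le\|\sigma_{1/\eta}\|_\Phi^2\le\|\sigma\|^2_\Phi.$$

Letting $\eta\to0$, we obtain Theorem (3.1).

Q.E.D.

## §4 Rational points

We now compare the number of rational points with the product of the local densities. We write $\mathrm{Av}_A$ for the average over $F\in\mathcal F(A)$. For a function $g$ on $V_{\mathbb A}$, we put $g^A(F)=g(\underline A^{-1}F)$.

**Theorem (4.1)** *Suppose that $B=B(A)$ satisfies $B^\iota/A^r\to\infty$ and $B\le A^{n/2+\kappa}$. Then for every $P\ge1$,*
$$\limsup_{A\to\infty}\ \mathrm{Av}_A\ \inf\Big(1,\ \Big|\frac{A^rN_F(B)}{cB^\iota}-\sigma_P^A(F)\Big|\Big)\ll P^{-1/2}.$$

*Proof.* Put $f(F)=A^rN_F(B)/(cB^\iota)$. Define $f_R(F)$ in the same way, counting only the points of $L(R,B)$. For a function $\varphi$ on $V_k$, put
$$\langle\varphi\rangle=A^{-N}\sum_{F\in V_k}\Phi(\underline A^{-1}F)\varphi(F).$$
We fix $R\ge1$ and $g\in\mathcal P$, and evaluate the three terms of $\langle(f_R-g^A)^2\rangle$.

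By Lemma (1.1) with $W=V$, we have $\langle(g^A)^2\rangle=\|g\|_\Phi^2$ for large $A$.

If $x\in L(R,B)$, then $V_x$ has an integral basis of size $\ll_RB^{1/n}=o(A)$. So for large $A$, Lemma (1.1) and (1.6) give

$$\langle f_Rg^A\rangle=\sum_{x\in L(R,B)}\omega_B(x)\delta_x(g\Phi).\tag{4.2}$$

The function $x\mapsto\delta_x(g\Phi)$ depends on finitely many places and is continuous on $\mathbb P^n(\mathbb A)$. By Lemma (1.7), its integral is $\int\sigma g\Phi$. By (1.4) and (1.8), it follows that
$$\langle f_Rg^A\rangle=\int\sigma g\Phi+O_g(R^{-1/2})+o(1).$$

Finally, expand $\langle f_R^2\rangle$ as a sum over pairs $(x,y)$. The pairs with $x=y$ contribute $A^r\langle f_R\rangle/(cB^\iota)$. The argument for (4.2), with $\Phi$ in place of $g\Phi$, shows that $\langle f_R\rangle\ll1$ for large $A$. So this contribution tends to $0$. The other pairs form the sum in Theorem (3.1). Hence $\limsup\langle f_R^2\rangle\le\|\sigma\|_\Phi^2$.

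Adding the three terms,
$$\limsup_{A\to\infty}\langle(f_R-g^A)^2\rangle\le\|\sigma-g\|_\Phi^2+O_g(R^{-1/2}).$$
Since $\Phi\ge1$ on $\Omega$, the Cauchy–Schwarz inequality gives $\mathrm{Av}_A|f_R-g^A|\ll\langle(f_R-g^A)^2\rangle^{1/2}$. Since $B\le A^{n-1}$, Theorem (2.1) gives $\mathrm{Av}_A|f-f_R|\ll R^{-1/2}+A^{-1/2}$. We let $A\to\infty$ and then $R\to\infty$, and obtain

$$\limsup_{A\to\infty}\mathrm{Av}_A|f-g^A|\ll\|\sigma-g\|_\Phi,\tag{4.3}$$

with a constant independent of $g$.

The function $\inf(1,|g-\sigma_P|)$ is bounded and continuous almost everywhere on $\Omega$. By the equidistribution of the points $\underline A^{-1}F$,
$$\lim_{A\to\infty}\mathrm{Av}_A\inf(1,|g^A-\sigma_P^A|)\ll\|g-\sigma_P\|_\Phi.$$
The space $\mathcal P$ is dense in the real space $L^2(V_{\mathbb A})$, and $\Phi$ is bounded. So $\mathcal P$ is also dense for the norm $\|\cdot\|_\Phi$. We add the last estimate to (4.3) and let $g\to\sigma$. The upper limit in the theorem is then $\ll\|\sigma-\sigma_P\|_\Phi\ll P^{-1/2}$.

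Q.E.D.

**Theorem (4.4)** (1) *The Hasse principle holds for almost all $X_F$.*

(2) *The proportion of $F\in\mathcal F(A)$ with $X_F(k)\ne\emptyset$ tends to $\prod_vp_v$, and this product is positive.*

(3) *Suppose that $\psi(A)\to\infty$. For almost all $F\in\mathcal F(A)$, either $F$ is not locally soluble, or the least height of a point of $X_F(k)$ lies between $\psi(A)^{-1}A^{r/\iota}$ and $\psi(A)A^{r/\iota}$.*

*Proof.* Let $\psi$ be as in (3), and put
$$B=\inf\big(\psi(A)A^{r/\iota},A^{n/2+\kappa}\big).$$
Since $r/\iota\le n/2$, Theorem (4.1) applies. Let $0<\eta<1$, and let $P$ be a positive integer. By that theorem,

$$\limsup_{A\to\infty}\frac{\#\{F\in\mathcal F(A)\mid N_F(B)=0,\ \sigma_P^A(F)>\eta\}}{\#\mathcal F(A)}\ll\eta^{-1}P^{-1/2}.\tag{4.5}$$

Let $\Pr$ be the uniform probability measure on $\Omega$. Let $Y_P\subset\Omega$ be the set of $(F_v)$ such that $X_{F_v}(k_v)\neq\emptyset$ for all $v\in S(P)$. It is closed because each $\mathbb P^n(k_v)$ is compact. The set $\{\sigma_P\le\eta\}$ is closed too, because $\sigma_P$ is lower semicontinuous.

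Suppose that $F$ is locally soluble, $N_F(B)=0$, and $F$ is not counted in (4.5). Then $\underline A^{-1}F\in Y_P\cap\{\sigma_P\le\eta\}$. By equidistribution, the upper density of such $F$ is at most the measure of this closed set. By Lemma (1.7)(3), (4), almost every point which belongs to infinitely many of these sets satisfies $0<\sigma\le\eta$. So Fatou's lemma gives
$$\limsup_{P\to\infty}\Pr\big(Y_P\cap\{\sigma_P\le\eta\}\big)\le\Pr(0<\sigma\le\eta).$$
We let $P\to\infty$ and then $\eta\to0$. It follows that the locally soluble $F$ with $N_F(B)=0$ have density $0$. This proves (1) and the upper bound in (3).

For the lower bound in (3), put $B'=\psi(A)^{-1}A^{r/\iota}$. If $B'<1$, there are no points of height at most $B'$. Otherwise Theorem (2.1) gives $\mathrm{Av}_AN_F(B')\ll\psi(A)^{-\iota}$, which tends to $0$.

It remains to prove (2). The upper density of the $F$ with a rational point is at most $\Pr(Y_P)$ for every $P$, and so at most $\prod_vp_v$. By (4.5) and equidistribution, the lower density is at least
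$$\Pr(\sigma_P>\eta)-O(\eta^{-1}P^{-1/2}).$$
Letting $P\to\infty$ and then $\eta\to0$, we see that it is at least $\Pr(\sigma>0)$. By Lemma (1.7)(4), this equals $\prod_vp_v$.

Finally, $\int_\Omega\sigma=\prod_{v\mid\infty}\int_{\Omega_v}\sigma_v$. Each factor is positive by Lemma (1.7)(1). Hence $\Pr(\sigma>0)>0$, and Theorem (4.4) is proved.

Q.E.D.
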